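# Goldstone Pole in the Exact Hamiltonian Scalar $\phi^4$ Theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the O(2) symmetric $\phi^4$ theory, cut off by a spatial lattice in two or more space dimensions, has a sharp Goldstone pole. For almost all bare parameters in the broken phase, the exact transverse propagator is asymptotic to $Z/(\omega^2+c^2\mathbf k^2)$ and the transverse field becomes free at long wavelengths. The proof uses neither a truncation nor a small parameter.

---

The Gaussian wave functional has long been used to study symmetry breaking beyond perturbation theory, although its variational "pion" mass does not vanish [1]. Dmitrašinović, Shepard and McNeil [2] recovered the Goldstone boson of the O(2) theory as a pole at zero four-momentum in the resummed four-point function. Versions for larger groups [3] and for general two-particle-irreducible truncations [4] followed. All of these concern approximations. The general theorem [5] gives a massless pole without approximation, but it needs Lorentz invariance, which a cut-off Hamiltonian lacks. Without it one obtains the absence of a gap [6] and, for reflection positive magnets, excitations whose mean energy lies between two multiples of $|\mathbf k|$ [7]. This leaves open whether the spectral weight forms a particle or is spread over a range of velocities. Sharp asymptotics are known for classical spin systems at sufficiently low temperature [8]. Rotational invariance has recently been derived from reflections in diagonal lattice planes [9], but our theory has no reflection that exchanges time with a space direction.

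In this note we show that the exact theory has a single pole with a single velocity. The coupling may be arbitrarily strong, and the system may be arbitrarily close to the phase boundary. The argument does omit a set of bare parameters of measure zero, and we do not know whether there are true exceptions.

The idea is to close the Schwinger-Dyson hierarchy with a controlled error. We show that a weak source turns the vacuum expectation value (v.e.v.) without changing its length. This is the "conservation of the modulus" postulated by Patashinskii and Pokrovskii [10]. To prove it we make quantitative the argument that equal energies imply equal invariant correlations [11,12], and combine it with an entropy estimate in the spirit of Ref. [13]. Two derivatives with respect to the source then express a three-point function as the square of the propagator. The resulting equation, together with positivity of the propagator in position space, forces the inverse propagator to be asymptotically a quadratic form.

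We work in $d\ge2$ space dimensions, put $D=d+1$, and set $\hbar$ and the lattice spacing to one. With $\phi=\phi_1+i\phi_2$ and $\lambda_0,J>0$, the Hamiltonian is
$$
\mathcal H=\sum_{\mathbf x}\Big[\tfrac12|\pi_{\mathbf x}|^2-\tfrac12m_0^2|\phi_{\mathbf x}|^2+\tfrac{\lambda_0}4|\phi_{\mathbf x}|^4-h\phi_{1\mathbf x}\Big]+\frac J2\sum_{\langle\mathbf{xy}\rangle}|\phi_{\mathbf x}-\phi_{\mathbf y}|^2 . \tag{1}
$$
For $d=3$, $J=1$, $h=0$ this is the theory of Ref. [2] with a lattice cut-off. A rescaling sets $J=1$ and replaces $(m_0^2,\lambda_0)$ by $(m_0^2/J,\lambda_0/J^{3/2})$. Thus "almost all $(m_0^2,\lambda_0)$ at $J=1$" is equivalent to "almost all $(J,m_0^2)$ at fixed $\lambda_0$".

We use Euclidean points $x=(\tau,\mathbf x)\in\mathbb R\times\mathbb Z^d$, and $\int$ includes the lattice sum. In the infinite-volume ground state at $h>0$ let
$$v_h=\langle\phi_1\rangle,\qquad G_h(x-y)=\langle\phi_2(x)\phi_2(y)\rangle .$$
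The vacuum is the limit $h\downarrow0$, with v.e.v. $v$ and propagator $G_0$. The broken phase is the region $v>0$. The energy distribution $S_{\mathbf k}$ of the state created by $\phi_2$ is defined by writing the spatial Fourier transform of $G_0$ as $\int e^{-E|\tau|}S_{\mathbf k}(dE)$. Our result is the following.

*For almost all bare parameters in the broken phase there are constants $0<Z,c<\infty$ such that*
$$
\lim_{\varepsilon\to0}\varepsilon^2\hat G_{\mu\varepsilon^2}(\varepsilon p)=\frac{Z}{\omega^2+c^2\mathbf k^2+Z\mu/v},\qquad p=(\omega,\mathbf k). \tag{2}
$$
*This holds for all $p$ if $\mu>0$, and for all $p$ with no vanishing component if $\mu=0$. For every $\mathbf k$ with no vanishing component and every bounded continuous $F$,*
$$
\lim_{\varepsilon\to0}\varepsilon\int F(E/\varepsilon)\,S_{\varepsilon\mathbf k}(dE)=\frac Z{2c|\mathbf k|}\,F(c|\mathbf k|). \tag{3}
$$
*In the vacuum, the variables $\varepsilon^{(D+2)/2}\int f(\varepsilon x)\phi_2(x)$, $f\in C_c^\infty(\mathbb R^D)$, converge jointly to the Gaussian field with propagator $Z/(\omega^2+c^2\mathbf k^2)$.*

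We need five known facts. On discretizing time, the path integral becomes a nearest-neighbour ferromagnet, and its correlation inequalities survive the continuous time limit [14]. A source $H(x)$ means a factor $\exp\operatorname{Re}\int\bar H\phi$. We write $\hat q^2=\omega^2+4J\sum_i\sin^2(k_i/2)$, and $\mathcal C$ for the operator with symbol $1/\hat q^2$.

(a) For bounded sources, all moments of $\phi(x)$ are bounded uniformly in the volume [14].

(b) On a torus with uniform source, $\langle\exp\int f\cdot\phi\rangle\le\exp\frac12(f,\mathcal Cf)$ for two-component $f$ with $\int f=0$. In particular $\hat G_h\le1/\hat q^2$. In infinite volume, $\hat G_h$ is a Stieltjes function of each variable $z=\omega^2$ or $z=\sin^2(k_i/2)$ with the others fixed, so that $|\partial\ln\hat G_h/\partial\ln z|\le1$ [15].

(c) For real $H\ge0$, the function $\langle\phi_2(x)\phi_2(y)\rangle$ is nonnegative and decreases with $H$ [16].

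(d) For real $H$ and for uniform $h$, respectively, we have the Ward identity and Bogoliubov's inequality [17],
$$
\int H(y)\langle\phi_2(x)\phi_2(y)\rangle\,dy=\langle\phi_1(x)\rangle,\qquad \hat G_h(q)\ge\frac{v_h^2}{hv_h+\langle|\phi|^2\rangle\hat q^2}. \tag{4}
$$

(e) With the factor $\exp\frac12\int(w\bar\phi+\tilde w\phi)$, the lattice partition function has no zeros when all $\operatorname{Re}w,\operatorname{Re}\tilde w>0$. It is a locally uniform limit of polynomials with the same property [18].

Logarithmic derivatives of such polynomials have nonnegative real part. By (e), so do $\langle\phi(x)\rangle$ and $\langle\bar\phi(x)\rangle$. Put $w=H(1+\zeta)$ and $\tilde w=H(1+\tilde\zeta)$ with $H>0$ bounded. Carathéodory's inequality along the complex line through $\zeta=\tilde\zeta=0$, followed by Cauchy's estimate, gives
$$
\begin{aligned}
|\langle\phi_i(x)\rangle|&\le C&&\text{if }|\zeta|,|\tilde\zeta|\le\tfrac34,\\
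\int H(y)\,|\langle\phi_i(x);\phi_j(y)\rangle|\,dy&\le C&&\text{if }|\zeta|,|\tilde\zeta|\le\tfrac12 .
\end{aligned} \tag{5}
$$
The semicolon denotes a covariance. The constants remain bounded as $H\to0$.

Our first task is to compare two states. We use a matrix form of the duplication method of Refs. [12,19]. Take independent copies $\phi,\phi'$ on a finite space-time lattice, with the same single-site potential, sources $H\ge|H'|$, and bond couplings $J_{xy}\ge J'_{xy}\ge0$. Write $\langle\!\langle\cdot\rangle\!\rangle$ for the joint expectation and set
$$
X=\begin{pmatrix}\phi&\phi'\\ \bar\phi'&\bar\phi\end{pmatrix}=e^{i\alpha\sigma_3}\,\Sigma\,e^{-i\beta\sigma_3},\qquad\Sigma=\begin{pmatrix}|\phi|&|\phi'|\\|\phi'|&|\phi|\end{pmatrix}, \tag{6}
$$
where $\alpha\mp\beta$ are the two phases. Let $W\ge0$ be a polynomial in the moduli that is invariant under $|\phi(x)|\leftrightarrow|\phi'(x)|$ at each $x$ separately. We claim that
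$$
\langle\!\langle W\,X(x_1)\otimes\cdots\otimes X(x_n)\rangle\!\rangle\quad\text{is positive semidefinite.} \tag{7}
$$

Without bonds and sources, consider the $j$ tensor factors at one site and order the moduli so that $\Sigma\ge0$. Averaging over $\alpha$, $\beta$ and the exchange of the moduli gives $\frac12\Pi(1+\sigma_1^{\otimes j})\Sigma^{\otimes j}\Pi$, where $\Pi$ is an orthogonal projection. This is positive because $\sigma_1$ commutes with $\Sigma$.

To include the interaction, let $e_\pm$ be the standard basis of $\mathbb C^2$ and put $b_\pm=e_+\otimes e_-\pm e_-\otimes e_+$. The bond and source terms in the exponent are
$$
\tfrac14\sum_\pm(J_{xy}\pm J'_{xy})\,b_\pm^\dagger\,[X(x)\otimes X(y)]\,b_\pm,\qquad\tfrac12\operatorname{tr}\left[\begin{pmatrix}H&H'\\\bar H'&H\end{pmatrix}X\right].
$$
Both are nonnegative combinations of diagonal matrix elements. Expanding the exponential therefore reduces Eq. (7) to the case just treated.

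For a monomial $A$ in $\phi$ and $\bar\phi$, let $e_A$ be the tensor with $e_+$ for each $\phi$ and $e_-$ for each $\bar\phi$. The matrix element of $\bigotimes X$ between $e_A$ and $e_A$ is $A$. Between $e_A$ and $e_{\bar A}$ it is the primed monomial $A'$. Hence
$$
\langle A\rangle\ge0,\qquad\langle\!\langle W\operatorname{Re}(A-A')\rangle\!\rangle\ge0,\qquad\langle A\rangle^2\langle B\rangle^2\le\langle AB\rangle\langle A\bar B\rangle . \tag{8}
$$
The second inequality uses the vector $e_A-e_{\bar A}$. The third is the Schwarz inequality for $e_{AB}$ and $e_{A\bar B}$ with identical copies.

Define the nonnegative deficits
$$\delta(A)=\langle A\rangle-\operatorname{Re}\langle A\rangle',\qquad\eta(A)=\delta(A)/\langle A\rangle .$$
Suppose $\langle\phi(x)\rangle$ has a positive lower bound. Then (a) and Eq. (8) bound every $\langle A\rangle$ above and below, by induction on the degree, so $\delta$ and $\eta$ are comparable. The second expression in Eq. (8) is a positive functional of $W$, and Hölder's inequality with (a) gives
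$$
\langle\!\langle W\operatorname{Re}(B-B')\rangle\!\rangle\le C\,\delta(B)^{1-\theta}. \tag{9}
$$
Here and below $\theta>0$ is arbitrarily small. Constants may depend on $\theta$ and on the degrees, but not on the positions of the fields.

Now let $A$ have degree $n$, and assign two tensor slots to each of its factors. Take
$$
\xi=b_+^{\otimes n}\otimes(e_{B_1\bar B_2}-e_{\bar B_1B_2}),\qquad\xi'=e_{A^2B_1B_2}-e_{\overline{A^2B_1B_2}} .
$$
In the Hermitian form (7) with $W=1$, the squared norm of $\xi'$ is $2\delta(A^2B_1B_2)$. That of $\xi$ is twice the left side of Eq. (9), with $B=B_1\bar B_2$ and $W=\prod_i2(|\phi(x_i)|^2+|\phi'(x_i)|^2)$. Their scalar product is
$$
2^{n+1}\operatorname{Re}\langle\!\langle AA'(B_1B_2'-B_1'B_2)\rangle\!\rangle=2^{n+1}\langle AB_1\rangle\langle AB_2\rangle\,[\eta(AB_1)-\eta(AB_2)].
$$
The Schwarz inequality gives the comparison we need:
$$
|\eta(AB_1)-\eta(AB_2)|^2\le C\,\delta(B_1\bar B_2)^{1-\theta}\,\eta(A^2B_1B_2). \tag{10}
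$$

As in Ref. [12], this also settles the existence of the states. At $h>0$, compare any limit of torus states with the increasing limit of states in boxes whose boundary bonds are deleted. The energy density is differentiable in $h$ by Eq. (5), so the two states have the same v.e.v. Eq. (10) with $B_2=1$ then shows inductively that all their moments agree. The limit $h\downarrow0$ exists by Eq. (8). The local expectations used below converge along with the moments, and inherit the inequalities above.

We can also remove the condition $\int f=0$ from (b). Replace $f$ by $f-(\int f)g$, where $g$ is the normalized indicator of a growing cube. Then $\int g\phi\to v_h$ in probability by Eq. (5), while $(g,\mathcal Cg)\to0$ because $D\ge3$. Fatou's lemma and the limit $h\downarrow0$ give, in the vacuum,
$$
\Big\langle\exp\int f\cdot(\phi-v)\Big\rangle\le\exp\tfrac12(f,\mathcal Cf). \tag{11}
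$$
In particular $v^2\ge\langle|\phi|^2\rangle-2\mathcal C(0,0)$, so the symmetry is broken for large $m_0^2$.

Write the quadratic part of the potential as $-J\sum\operatorname{Re}\phi_{\mathbf x}\bar\phi_{\mathbf y}-a\sum|\phi_{\mathbf x}|^2$, where $a=m_0^2/2-dJ$. The v.e.v. increases with $J$ and $a$ [19]. Up to a null set, the broken phase is therefore a countable union of compact rectangles in the $(J,a)$ plane, on each of which $v$ is bounded below. Fix one rectangle and let $\mathbb E$ denote the average over it. All constants below are uniform on the rectangle.

We now prove the conservation of the modulus. Let $Q$ be a space-time cube centred at the origin, whose side $L$ is a large power of two. Let $\chi$ be its indicator and $V=L^D$ its volume. Let $\psi$ be a real function supported in $Q$, independent of the couplings, with $|\psi|\le1$. Perturb the vacuum by the source $u\chi(1+it\psi)$, call the resulting state $\langle\cdot\rangle_t$, and put
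$$
M=\langle\phi\rangle_t,\qquad\Phi(t)=\frac1V\int_Q\big(\langle\phi_1\rangle_t^2+\langle\phi_2\rangle_t^2\big),\qquad K=uL^2 .
$$
We shall show that, for real $|t|\le\frac12$,
$$
\mathbb E\,|\Phi(t)-v^2|\le CKL^{-1/8}\qquad\text{if}\quad K_0\equiv L^{-5(D-2)/8}\le K\le L^{1/8}. \tag{12}
$$

On a torus, take the unprimed source $h+2u\chi$. Take the primed source to be either $h+u\chi(1+it\psi)$ or $h$. By (a), the logarithms of the two partition functions differ by at most $CuV$. The derivatives of this difference with respect to $J$ and $a$ are the total deficits of the bond and site terms. Integrating over the rectangle gives
$$
\mathbb E\int\Big[\delta\big(|\phi(x)|^2\big)+\sum_{i=1}^d\delta\big(\phi(x)\bar\phi(x+\hat\imath)\big)\Big]dx\le CuV, \tag{13}
$$
where $\hat\imath$ is a spatial unit vector. The integrand is nonnegative, so the bound survives in infinite volume and at $h=0$.

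Call a monomial neutral if it has equally many factors $\phi$ and $\bar\phi$. Consider the neutral equal-time monomials $A$ of degree $2n$ supported in $[-\ell,\ell]^d$, and write $A_x$ for their translates. Let $R_n$ be the largest value of $\mathbb E\,V^{-1}\int_Q\eta(A_x)\,dx$.

Each such $A$ is reduced to $|\phi(0)|^{2n}$ by at most $2nd\ell$ moves of one factor along a bond. Apply Eq. (10) to each move, with $B_1$ and $B_2$ the old and new factors. The monomial on its right side is neutral of degree $4n$. For the final monomial, Eq. (9) gives $\delta(|\phi|^{2n})\le C\delta(|\phi|^2)^{1-\theta}$. Eq. (13) and the Schwarz and Jensen inequalities now yield
$$
R_n\le C\big(\ell^2u^{1-\theta}R_{2n}\big)^{1/2}+Cu^{1-\theta}.
$$
Each $R_n$ is bounded. Finitely many iterations therefore give $R_1\le C\ell^2u^{1-\theta}$, with a new but still arbitrarily small $\theta$.

Let $\ell$ and $\ell'$ be the powers of two nearest to $L^{3/4}$ and $L^{7/8}$. On $L^2(Q)$, let $P$ average at each fixed time over a partition into spatial blocks of side $\ell$. Let $P'\le P$ average over space-time blocks of side $\ell'$. The equal-time free propagator is $O(1/|\mathbf k|)$, so $\operatorname{tr}P\mathcal CP\le CV\ell^{2-D}$. By Eq. (11), the vacuum value of $V^{-1}\langle\|P\phi\|^2\rangle$ is thus $v^2+O(\ell^{2-D})$. Using the bound on $R_1$ for both primed sources, we find
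$$
\mathbb E\,\big|V^{-1}\langle\|P\phi\|^2\rangle_t-v^2\big|\le C\big(\ell^2u^{1-\theta}+\ell^{2-D}\big). \tag{14}
$$

To pass from the block field to its mean we use the identity
$$
\langle\|P\phi\|^2\rangle_t-V\Phi(t)=\langle\|P(\phi-M)\|^2\rangle_t-\|(1-P)M\|^2 . \tag{15}
$$
Let $\mathcal S$ be the relative entropy of $\langle\cdot\rangle_t$ with respect to the vacuum. If $Y$ is the centred source term, convexity gives $\mathcal S\le\ln\langle e^{2Y}\rangle$. Since $\|\chi\mathcal C\chi\|\le CL^2$, Eq. (11) implies $\mathcal S\le CK^2V/L^2$.

For any orthogonal projection $T$ with $\|T\mathcal CT\|\le b$, we have
$$
\|T(M-v)\|^2\le2b\mathcal S,\qquad\langle\|T(\phi-v)\|^2\rangle_t\le4b\mathcal S+4\operatorname{tr}T\mathcal CT . \tag{16}
$$
Both follow from the entropy inequality $\langle F\rangle_t\le\mathcal S+\ln\langle e^F\rangle$. For the first, use Eq. (11) with $f=T(M-v)/b$. For the second, average Eq. (11) over Gaussian $f$ to get
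$$\big\langle e^{\|T(\phi-v)\|^2/4b}\big\rangle\le\det(1-T\mathcal CT/2b)^{-1}\le e^{\operatorname{tr}(T\mathcal CT)/b}.$$

By the Poincaré inequality we may take $b=C\ell^2$ for $T=1-P$, and $b=C\ell'^2$ for $T=P-P'$. The last term of Eq. (15) is therefore at most $CVK^2L^{-1/2}$. The variance term has two bounds:
$$
V^{-1}\langle\|P(\phi-M)\|^2\rangle_t\le C\ell^{2-D}+C\min\Big\{K^2,\ K^2L^{-1/4}+\frac1{u\ell'^D}\Big\}.
$$
The first uses $T=P$ and $b=CL^2$. The second uses $T=P-P'$, together with Eq. (5) for the variance of $P'\phi$.

Use the first bound when $K\le L^{-1/8}$. Otherwise use the second, noting that $1/(u\ell'^D)\le CL^{-5/8}/K\le CKL^{-3/8}$. In the range of Eq. (12) we also have $\ell^{2-D}\le CKL^{-1/8}$ and, for small $\theta$, $\ell^2u^{1-\theta}\le CKL^{-1/8}$. Eqs. (14) and (15) now prove Eq. (12).

Next we differentiate twice in $t$. By Eq. (5), $\Phi$ is bounded and analytic in $|t|<\frac34$. Let $I$ be the integral of $|\Phi-v^2|$ over $[-\frac12,\frac12]$. The Legendre coefficients of $\Phi-v^2$ on this interval are at most $C\min\{(n+1)I,2^{-n}\}$. Summing the series bounds its value and second derivative at zero by $CI^{1-\theta}$. Since $K\ge K_0$, Jensen's inequality with small $\theta$ gives
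$$
\mathbb E\big[\,|\Phi(0)-v^2|+|\Phi''(0)|\,\big]\le CKL^{-1/9}. \tag{17}
$$

Let $G^Q_u$ be the $\phi_2$ propagator at $t=0$, regarded as an operator on $L^2(Q)$. Then
$$
\frac V2\Phi''(0)=u^2\|G_u^Q\psi\|^2+\int_Q\langle\phi_1(x)\rangle_{t=0}\;u^2\Big\langle\phi_1(x);\Big(\int\psi\phi_2\Big)^2\Big\rangle_{t=0}dx .
$$
The second factor in the integrand is $\partial_t^2\langle\phi_1(x)\rangle_t$ at zero, which is bounded by Eq. (5). The first factor is at least $v$, and its mean excess over $v$ is at most $(\Phi(0)-v^2)/2v$. We may therefore replace it by $v$, and the integral becomes $vu^2\partial_u(\psi,G^Q_u\psi)$. Thus
$$
\mathbb E\,\big|v\,\partial_u(\psi,G_u^Q\psi)+\|G_u^Q\psi\|^2\big|\le CL^{D+2-1/9}/u .
$$

Sources with $K\le K_0$ are too weak to matter. By Eq. (11), the density of the perturbed state relative to the vacuum differs from one by at most $CK_0L^{(D-2)/2}\le CL^{-1/8}$ in $L^2$. Eq. (11) also bounds fourth moments, so $\|G^Q_u-\chi G_0\chi\|\le CL^{2-1/8}$. The integral of $\|G^Q_u\psi\|^2$ over this range of $u$ is then at most $CK_0L^{D+2}$. Integrating over the remaining range, we obtain the closed equation
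$$
\mathbb E\sup_{0\le u\le L^{-15/8}}\Big|(\psi,G_u^Q\psi)-(\psi,G_0\psi)+\frac1v\int_0^u\|G_s^Q\psi\|^2ds\Big|\le CL^{D+2-1/10}. \tag{18}
$$

We first apply this to a uniform source. By (c) and (d), $\rho_h=hG_h/v_h$ is an even probability density on the torus, with $1-\hat\rho_h(q)\le C|q|^2/h$. Taking the lowest nonzero momenta bounds its second moment by $C/h$. No mass escapes, and these statements hold in infinite volume too.

Facts (c) and (d) also give $G_u\le G^Q_u\le G_0$ as kernels, and $u\int_QG_u^Q(x,y)\,dy\le v_u$. Hence, for $x\in Q$,
$$
\int_Q\big|G_u^Q(x,y)-G_u(x-y)\big|\,dy\le\frac{v_u}u\int_{Q^c}\rho_u(x-y)\,dy . \tag{19}
$$
The right side is at most $C/u$, and its average over $x\in Q$ is at most $C/(Lu^{3/2})$. The same two bounds then hold for $|G_u^Q\psi-\hat G_u(q)\psi|$ when $\psi=\chi\cos q\cdot x$ or $\psi=\chi\sin q\cdot x$.

Add Eq. (18) for these two functions, with $L$ the power of two nearest to $h^{-1/2-1/60}$. The relative errors $hL^{2-1/10}$ and $1/(L\sqrt h)$ are both $O(h^{1/60})$, so
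$$
\mathbb E\sup_{h/4\le u\le h}\Big|\hat G_h(q)-\hat G_u(q)+\frac1v\int_u^h\hat G_s(q)^2ds\Big|\le Ch^{-1+1/60}. \tag{20}
$$

Fix $\Lambda$ and let $|q|^2\le\Lambda h$. By Eq. (4), $\hat G_u(q)$ is comparable to $1/h$ for these $u$. Put $g(u)=\hat G_h+v^{-1}\int_u^h\hat G_s^2ds$, so that $(1/g)'=\hat G_u^2/(vg^2)$. Since Eq. (20) bounds $g-\hat G_u$, integration gives $1/\hat G_h-1/\hat G_u=(h-u)/v$, with a maximal error of mean $O(h^{61/60})$.

Subtract the same relation at $q=0$, and sum over the intervals $[h/4^{j+1},h/4^j]$. For $\Gamma_h(q)=1/\hat G_h(q)-h/v_h$ the result is
$$
\mathbb E\sup_{|q|^2/\Lambda\le u\le h}|\Gamma_u(q)-\Gamma_h(q)|\le C_\Lambda h^{61/60}.
$$
Choose $h_n=4^{-0.99n}$, so that $\sum4^nh_n^{61/60}<\infty$. For almost all couplings we then have, for every rational $p$ and every positive integer $\Lambda$,
$$
\sum_n4^n\sup_{4^{-n}/\Lambda\le u\le h_n}\big|\Gamma_u(2^{-n}p)-\Gamma_{h_n}(2^{-n}p)\big|<\infty . \tag{21}
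$$

Positivity of $\rho_h$ now determines the momentum dependence. Define
$$
\Psi_n(p)=\frac{4^nh_n}{v_{h_n}}\int\big(1-\cos2^{-n}p\cdot x\big)\rho_{h_n}(x)\,dx=4^n\Gamma_{h_n}(2^{-n}p)+O(4^{-n/100}).
$$
We have $0\le\Psi_n(p)\le C|p|^2$. The functions $\sqrt{\Psi_n}$ are even and subadditive, hence uniformly Lipschitz. Since $(1-\cos\alpha)(1-\cos\beta)\ge0$,
$$
\Psi_n(p+p')+\Psi_n(p-p')\le2\Psi_n(p)+2\Psi_n(p'). \tag{22}
$$

For rational $p$, Eq. (21) says that $\Psi_{n+1}(2p)-4\Psi_n(p)$ is absolutely summable. Eq. (22) gives $\Psi_{n+1}(2p)\le4\Psi_{n+1}(p)$. The bounded sequence $\Psi_n(p)$ thus increases up to summable errors, and so it converges. By equicontinuity it converges for all $p$, to a continuous function with $\Psi(2p)=4\Psi(p)$.

Apply the limit of Eq. (22) to the pair $p+p'$, $p-p'$. By this scaling law the result is the reverse of Eq. (22). So $\Psi$ obeys the parallelogram law and is a quadratic form. Time reflection and the lattice symmetries leave only the terms $\omega^2$ and $\mathbf k^2$.

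Eq. (21) also shows that $\varepsilon^{-2}/\hat G_{\mu\varepsilon^2}(\varepsilon p)\to\Psi(p)+\mu/v$ along $\varepsilon=2^{-n}$. The convergence is locally uniform in $\mu>0$. It is locally uniform in $p$ by the second moment bound on $\rho_h$, and so it holds for all $\varepsilon\to0$. Letting $\mu\downarrow0$ in the bounds (b) and (d), we get
$$
\omega^2+J\mathbf k^2\le\Psi(p)\equiv\frac{\omega^2+c^2\mathbf k^2}Z\le\frac{\langle|\phi|^2\rangle}{v^2}\,(\omega^2+J\mathbf k^2). \tag{23}
$$
This defines $Z$ and $c$, and proves Eq. (2) for $\mu>0$.

The case $\mu=0$ needs a further argument, because the source is then removed before the momentum becomes small. Let $1/\varepsilon$ and $N\ge4$ be powers of two. Take $L=N/\varepsilon$ and $u=\mu\varepsilon^2$, and let $\psi$ be the indicator of the central cube of side $1/\varepsilon$. For almost all couplings and every such $N$, the remainder in Eq. (18) is $o(\varepsilon^{-D-2})$, since its normalized mean is summable.

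We have $0\le G^Q_s\psi\le G_0\psi$, and
$$\|\chi G_0\psi\|^2\le CN\varepsilon^{-D-4}.$$
To see this, use $\hat G_0\le C/|q|^2$ and $|\hat\psi|\le\varepsilon^{-D}$. Momenta below $1/L$ contribute at most $C\varepsilon^{-D}L^{2-D}$ to $G_0\psi$ pointwise. The others contribute at most $C\varepsilon^{-2D}\int_{1/L<|q|<\varepsilon}|q|^{-4}dq+C\varepsilon^{-D-4}$ to its squared norm.

By Eq. (2), the law of $\varepsilon x$ under $\rho_u$ tends to the law with characteristic function $1/(1+v\Psi/\mu)$. This law has exponential tails on the scale $\mu^{-1/2}$. Eqs. (18) and (19) therefore give
$$
\limsup_{\varepsilon\to0}\varepsilon^{D+2}\big(\psi,(G_0-G_{\mu\varepsilon^2})\psi\big)\le C\mu N+\frac C\mu e^{-N\sqrt\mu/C}. \tag{24}
$$
With $N$ of order $\mu^{-3/4}$, the right side vanishes as $\mu\downarrow0$.

The kernel $G_0-G_u$ is nonnegative and increases with $u$. By enlarging the cube, the same conclusion follows for every bounded test function $f(\varepsilon x)$ with $f$ of compact support, and for all $\varepsilon\to0$. Hence $\varepsilon^2\hat G_0(\varepsilon p)\to1/\Psi(p)$ weakly. The logarithmic derivative bound in (b) makes these functions equicontinuous away from the coordinate planes, so there the convergence is pointwise. This completes the proof of Eq. (2).

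To obtain Eq. (3), let $\nu_\varepsilon$ be the image of $2E\,S_{\varepsilon\mathbf k}(dE)$ under $s=E/\varepsilon$. Eq. (2) reads
$$
\int\frac{\nu_\varepsilon(ds)}{\omega^2+s^2}\longrightarrow\frac Z{\omega^2+c^2\mathbf k^2}.
$$
The bound $\hat G_0\le1/\hat q^2$ gives $\int\nu_\varepsilon\le1$ and $\int s^{-2}\nu_\varepsilon\le C/\mathbf k^2$. Uniqueness of the Stieltjes transform shows that $\nu_\varepsilon\to Z\delta_{c|\mathbf k|}$ vaguely. The same two bounds prevent $\nu_\varepsilon/2s$ from losing mass at infinity or at zero, which proves Eq. (3).

It remains to show that the limit is Gaussian. We do so from the absence of zeros, in the manner of Ref. [20]. Let $|f|\le1$, and choose $L$ comparable to $1/\varepsilon$ so that $Q$ contains the support of $f(\varepsilon x)$. With $u=L^{-(D+2)/2}$, put
$$
Y_1=u\int_Q(\phi_1-v),\qquad Y_2=u\int f(\varepsilon x)\phi_2 .
$$
Convexity gives $0\le\ln\langle e^{Y_1}\rangle\le uV(\Phi(0)-v^2)/2v$. By Eq. (17), the mean of the right side is $O(L^{-1/9})$, which is summable over powers of two. For almost all couplings, therefore, $\langle e^{Y_1}-1-Y_1\rangle\to0$, and $Y_1\to0$ in probability.

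By Eq. (11), along subsequences $\langle e^{sY_1+zY_2}\rangle$ tends to an even entire function of $z$. This function is independent of $s>0$ and is bounded by $e^{C|z|^2}$. By (e) and Hurwitz's theorem it has no zeros in $|z|<s$, and hence none at all. Hadamard's theorem makes it a Gaussian, whose variance is fixed by Eq. (2). Joint convergence follows by linearity in $f$, and the proof is complete.

These results show what becomes of the two "pions" of Ref. [2], the massive elementary excitation and the massless bound state. In the exact theory the massless pole appears in the propagator of the elementary field, with residue $v^2/\langle|\phi|^2\rangle\le Z\le1$. By Eq. (3) it carries, in the limit, the entire norm of the state created by $\phi_2$. Eq. (3) also lets us remove the time smearing with an error that is small in mean square. The distribution of $\phi_2$ in the exact vacuum wave functional is therefore Gaussian at long wavelengths, with covariance $Z/(2c|\mathbf k|)$. Up to normalization this is the kernel of the variational Ansatz, with zero in place of the variational mass. With a small explicit breaking, Eq. (2) gives the Gell-Mann–Oakes–Renner law $m_\pi^2=Zh/v$ in the scaling limit.

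The pole is asymptotic: its width is $o(|\mathbf k|)$, and we do not claim a stable particle at finite momentum. We have not treated O($N$) with $N>2$, since Eq. (7) is specific to two components. To summarize, for almost all bare parameters in the broken phase, the cut-off O(2) theory has a sharp Goldstone mode with a definite velocity and residue, without any approximation to its dynamics.
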